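\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide,enumitem,hyperref}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}\newcommand{\Q}{\mathbb Q}
\newcommand{\p}{\partial}\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}\newcommand{\cT}{\mathcal T}\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cH}{\mathcal H}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\m}{\mathsf m}\newcommand{\sfb}{\mathsf b}
\DeclareMathOperator{\sech}{sech}\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\begin{document}
\title[Unbounded Sobolev orbits]{Unbounded Sobolev orbits for the periodic Zakharov-Kuznetsov equation}
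\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long time behaviour of the Zakharov-Kuznetsov equation on $\T^2$. For every $3/2<s<2$ we construct solutions which exist for all positive times and are unbounded in $H^s(\T^2)$. Their data can be taken arbitrarily close in $H^s$ to any function that does not depend on the transverse variable, and in particular to zero.
\end{abstract}
\maketitle

\section{Introduction}
This paper is concerned with real valued solutions of the initial value problem
\begin{equation}\label{zk}
\begin{cases}
\p_tu+\p_x\Delta u+u\p_xu=0,\qquad (x,y)\in\T^2=\R^2/(2\pi\Z)^2,\\
u(0,x,y)=u_0(x,y).
\end{cases}
\end{equation}
The Zakharov-Kuznetsov (ZK) equation \eqref{zk} models ion-acoustic waves in a magnetized plasma \cite{ZK,LLS}. Its mass and energy are conserved and control the $H^1$ norm. Its solutions independent of $y$ are those of the Korteweg-de Vries (KdV) equation, and they stay bounded in every Sobolev space $H^s$, $s\ge0$, that contains their data \cite{KST}.

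Linares, Panthee, Robert and Tzvetkov \cite{LPRT} proved that \eqref{zk} is locally well-posed in $H^s(\T^2)$ for $s>5/3$. They also showed that resonances make the problem quasi-linear: the flow map is not locally uniformly continuous. The threshold was lowered to $s>3/2$ by Schippa \cite{S} and to $s>1$ by Kinoshita and Schippa \cite{KS}. On $\R^2$ and $\R\times\T$, polynomial upper bounds on the growth of Sobolev norms are known \cite{CV,NK}.

We ask what the resonances do over infinite times. Can a solution on the torus send energy to ever higher frequencies, so that a Sobolev norm above $H^1$ is unbounded? For Hamiltonian equations on compact domains this question goes back to Bourgain \cite{B}. Our result answers it for \eqref{zk}. We denote by $\Pi$ the average in $y$.

\begin{theorem}\label{main}
Let $3/2<s<2$, let $U_0=U_0(x)$ belong to $H^s(\T)$, and let $\tau>0$. There exists $u_0\in H^s(\T^2)$ with $\|u_0-U_0\|_{H^s}\le\tau$ such that the solution of \eqref{zk} is defined for all $t\ge0$, belongs to $C([0,\infty);H^s(\T^2))$, and satisfies
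\[
\limsup_{t\to+\infty}\|u(t)\|_{H^s}=+\infty .
\]
Moreover, $u$ is bounded in $H^{3/2}$ and $\|u(t)-\Pi u(t)\|_{H^{3/2}}\to0$ as $t\to+\infty$.
\end{theorem}

Thus every periodic KdV solution, including $0$, is transversely unstable in $H^s$, with unbounded amplification. As far as we know, not even an arbitrarily large finite growth of Sobolev norms above $H^1$ had been established for \eqref{zk}.

Large finite growth was obtained for the cubic Schr\"odinger equation on $\T^2$ in \cite{CKSTT}, near its one-dimensional finite gap tori in \cite{GHHMP}, and for a quasi-linear fractional model in \cite{MM}. Unbounded orbits are known for modified Schr\"odinger nonlinearities \cite{H}, for the Szeg\H o equation \cite{GG}, and for the Schr\"odinger equation on $\R\times\T^d$ \cite{HPTV}. Very recently Chen constructed infinite cascades for the defocusing cubic half-wave and Schr\"odinger equations on tori \cite{Ch1,Ch2}. These unbounded orbits all concern cubic or Schr\"odinger type equations with no derivative in the nonlinearity, and none of these results is used here.

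As in \cite{CKSTT} we use a finite closed set of resonant frequencies, and as in \cite{H} we superpose infinitely many finite growth events. The difficulty in such a superposition is that the debris of one event perturbs the next, which is much weaker and slower. We overcome it by designing events that leave no transverse debris. After each excursion, all the modes involved are absorbed exponentially fast by the integrable KdV subsystem. The $j$-th event takes place among functions of period $2\pi/N_j$ in $y$, with $N_j$ dividing $N_{j+1}$, and the solution approaches these nested invariant spaces one after the other. Hyperbolicity replaces any small divisor analysis.

The growth itself comes from a wave packet that is carried along a level curve of the dispersion relation by waves of much smaller frequency. Transport of this kind was predicted for drift waves in \cite{BNZ}. Unstable directions are handled by a topological shooting argument, as in \cite{CMM}.

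Since \eqref{zk} is invariant under $u\mapsto u(-t,-x,y)$, we work with \emph{negative times} from now on. Section \ref{sec2} collects estimates, Section \ref{sec3} constructs an excursion for the resonant system, Section \ref{sec4} attaches it to a true solution, and Section \ref{sec5} iterates.

\section{Preliminary estimates}\label{sec2}

Fix $s\in(3/2,2)$ and put
\[
c=\frac{2-s}8,\qquad a_0=\frac s2+\frac34,\qquad \iota=\min\Big(\frac c6,\,a_0-\frac32\Big).
\]
We write $\zeta=(k,\eta)$, $k_\zeta=k$ and $e_\zeta=e^{i(kx+\eta y)}$. Integrals are normalized, $\|\cdot\|$ is the $L^2$ norm, $\|f\|_\cA=\sum|\widehat f(\zeta)|$, and $P_{\le K}$, $P_{>K}$ are sharp frequency projections. The space $Y_N$ of real functions with frequencies in $(\Z\setminus\{0\})\times N\Z$ is invariant under \eqref{zk}. Let $\cL=\p_t+\p_x\Delta$, $\varphi(\zeta)=k^3+k\eta^2$, and
\[
\Omega(\alpha,\beta)=\varphi(\alpha+\beta)-\varphi(\alpha)-\varphi(\beta)=\nabla\varphi(\alpha)\cdot\beta+\nabla\varphi(\beta)\cdot\alpha .
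\]
In particular
\begin{equation}\label{om1}
\Omega\big((\ell,0),(k,\eta)\big)=\ell\big(3k(k+\ell)+\eta^2\big).
\end{equation}
By \cite{S}, for $a>3/2$ a smooth solution of \eqref{zk} exists on a time interval depending only on the $H^a$ norm of its data, and the flow extends continuously to $H^a$.

\medskip
We next recall the Birkhoff coordinates of KdV. Let $H^m_0$ be the space of real functions in $H^m(\T)$ with mean zero, let $h^m$ be the space of complex sequences with $\sum_{k\ge1}k^{2m}|z_k|^2<\infty$, and let $\mathcal FU=(\widehat U(k))_{k\ge1}$. There is a map $\Psi$ with the following properties.
\begin{enumerate}[label=(K\arabic*)]
\item For every integer $m\ge0$, $\Psi:H^m_0\to h^m$ is a real analytic diffeomorphism. One has $d\Psi(0)=\mathcal F$, and $\mathcal F^{-1}\Psi$ preserves the symplectic form $\int(\p_x^{-1}f)g$. See \cite{KP} and \cite[Theorem 1.3]{KST}.
\item For every integer $m\ge0$, $\Psi-\mathcal F:H^m_0\to h^{m+1}$ is real analytic and bounded on bounded sets \cite[Theorem 1.4]{KST}.
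\item In the variables $z=\Psi(U)$, the equation $\cL U+U\p_xU=0$ reads $\dot z_k=i\omega_k(z)z_k$. Each $\omega_k$ is real analytic on $h^0$ and depends only on the moduli $|z_l|$. Moreover $\omega_k=k^3+O(1/k)$, locally uniformly on $h^1$. See \cite{KST,KM}.
\end{enumerate}
A \emph{finite gap torus} is a set $\cT=\{U:|\Psi_k(U)|=R_k\text{ for all }k\}$, where the set $\cS=\{k:R_k\ne0\}$ is finite. It is a compact subset of $C^\infty$. The symplectic form puts $H^1_0$ and $H^{-2}_0$ in duality. Hence (K1) gives, for $V$ in an $H^1$ neighbourhood of $\cT$,
\begin{equation}\label{dual}
\|d\Psi(V)f\|_{h^{-2}}\sim\|f\|_{H^{-2}} .
\end{equation}

\medskip
We turn to energy estimates. Let $\m$ be a smooth radial function with $0\le \m\le1$, equal to $0$ for $|\zeta|\le1$ and to $1$ for $|\zeta|\ge2$. Put $\m_K=\m(\cdot/K)$ and
\[
\Lambda_K(f,w)=\int fw\,\p_x\m_K(D)w=\frac i2\sum_{\zeta_1+\zeta_2+\zeta_3=0}\sfb\,\widehat f(\zeta_1)\widehat w(\zeta_2)\widehat w(\zeta_3),
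\]
where $\sfb=k_2\m_K(\zeta_2)+k_3\m_K(\zeta_3)$. Then $|\sfb|\lesssim\min(|\zeta_1|,\max|k_j|)$, and $\sfb=0$ unless $R:=\max|\zeta_j|\ge K$.

Let $\Phi=\sum\varphi(\zeta_j)$, and let $\Sigma$ be a symmetric set of triples on which $\Phi\neq0$. Define $\cC(f,w,w')=\frac12\sum_\Sigma\frac{\sfb}{\Phi}\widehat f(\zeta_1)\widehat w(\zeta_2)\widehat{w'}(\zeta_3)$. The contribution of $\Sigma$ to $\Lambda_K(f,w)$ equals
\begin{equation}\label{nf}
\frac d{dt}\cC(f,w,w)-\cC(\cL f,w,w)-2\cC(f,\cL w,w).
\end{equation}
We shall use the norms
\begin{gather*}
\|f\|_{\cH_N}=\|\langle D\rangle^{1+\iota}\langle D/N\rangle^{1/2}f\|,\\
[f]_N=\|f\|_{\cH_N}+\|\langle D\rangle^{-1}\cL f\|_{\cH_N},\qquad [w]_*=\|w\|+\|\cL w\|_{H^{-1}} .
\end{gather*}
Uniformly in $N$, the space $\cH_N$ is an algebra and $H^{a_0}\subset\cH_N\subset\cA$.

\begin{lemma}\label{energy}
Let $f,w$ be smooth and $2\pi/N$-periodic in $y$. Below, $\cC$ denotes a suitable function of $t$.
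\begin{enumerate}[label=(\roman*)]
\item $|\Lambda_K(f,w)|\lesssim\|\nabla f\|_\cA\|w\|^2$.
\item $|\Lambda_K(f,w)-\dot\cC|\lesssim[f]_N[w]_*^2$, with $|\cC|\lesssim K^{-1}\|f\|_{\cH_N}\|w\|^2$.
\item Let $V(t,x)$ have mean zero and frequencies at most $K/10$, and let $\|V\|_\cA+\|\cL V\|_\cA\le A$. Then $|\Lambda_K(V,w)-\dot\cC|\lesssim AK^{-1}[w]_*^2$, with $|\cC|\lesssim AK^{-2}\|w\|^2$.
\item Let $U(t,x)$ have mean zero, with $U$ and $\p_tU$ bounded in $C^{10}$. Then, with $|\cC|\lesssim K^{-2}\|w\|^2$,
\[
|\Lambda_K(U,w)-\dot\cC|\lesssim K^{-2}\|w\|^2+K^{-1}\|w\|\,\|\cL w+\p_x(Uw)\|_{H^{-1}} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from $|\sfb|\lesssim|\zeta_1|$.

For (ii), restrict $\langle\zeta_1\rangle$ and $R$ to dyadic sizes $N_1$ and $R_0$. We claim that, for $L\gtrsim R_0$ and $f_j\ge0$ supported in $\Z\times N\Z$,
\begin{equation}\label{count}
\sum_{|\Phi|\le L}|\sfb|\prod_{j}f_j(\zeta_j)\lesssim N_1\langle N_1/N\rangle^{1/2}(L/R_0)^{1/2}\prod_j\|f_j\|_{\ell^2}.
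\end{equation}
Suppose first that $N_1\ll R_0$, and fix $\zeta_2$. There are $O(\langle N_1/N\rangle)$ values of $\eta_1$. Since $|\p_{k_1}\Phi|\sim R_0^2$, each of them allows $O(1+L/R_0^2)$ values of $k_1$. The Cauchy-Schwarz inequality and $|\sfb|\lesssim N_1$ give \eqref{count}.

Suppose next that $N_1\sim R_0$. Fix the frequency $\zeta_i$ with the largest $|k_i|$, and let $j\ne i$. There are $O(\langle N_1/N\rangle)$ values of $\eta_j$, and $\Phi$ is a quadratic polynomial in $k_j$ with leading coefficient $-3k_i$. This leaves $O(1+(L/|k_i|)^{1/2})$ values of $k_j$. As $|\sfb|\lesssim|k_i|\lesssim R_0$, we obtain \eqref{count} again.

Now use \eqref{count} with $L\sim R_0$ on $\{|\Phi|\le R\}$, and \eqref{nf} on $\Sigma=\{|\Phi|>R\}$. Summing \eqref{count}, divided by $L$, over dyadic $L\gtrsim R_0$ shows that $\cC$ gains a factor $R_0^{-1}$. This factor can be placed on any of the three functions. The sum over $N_1$ converges because $\iota>0$. For $N_1\ll R_0$ the sum over $R_0$ converges by Cauchy-Schwarz. This proves (ii).

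In (iii) we apply \eqref{nf} to all the triples with $\sfb\neq0$. By \eqref{om1}, for $\zeta_1=(\ell,0)$ and $\zeta_2=\zeta$,
\[
\frac{\sfb}{\Phi}=\beta(\ell,\zeta):=\frac{\int_0^1\p_k(k\m_K)(\zeta+\sigma\zeta_1)\,d\sigma}{3k(k+\ell)+\eta^2},\qquad|\p_k^j\beta|\lesssim(K+|\zeta|)^{-2-j}\quad(j=0,1),
\]
and (iii) follows.

In (iv) we treat $P_{>K/10}U$ by (i), and $V=P_{\le K/10}U$ as in (iii). Only the term $\cC(V,\p_x(Uw),w)$ needs a better bound. Write $\cC(V,w,w')=\langle\mathsf Cw,w'\rangle$ with $\mathsf C$ symmetric, and $\p_x(Uw)=\mathsf Aw+\frac12(\p_xU)w$ with $\mathsf A$ skew. Then $\langle\mathsf Cw,\mathsf Aw\rangle=\frac12\langle[\mathsf C,\mathsf A]w,w\rangle$. The coefficient of $\widehat V(\ell)\widehat U(\ell')$ in the commutator is a constant multiple of
\[
\beta(\ell,\zeta+(\ell',0))(k+\ell'/2)-(k+\ell+\ell'/2)\beta(\ell,\zeta)=O(\langle\ell\rangle\langle\ell'\rangle^2K^{-2}).
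\]
Hence $\|[\mathsf C,\mathsf A]\|\lesssim K^{-2}$.
\end{proof}

To measure high frequency tails, put $p=10(1+16/c)$ and, for dyadic $K$,
\[
K_-=K^{1/(1+c/16)},\qquad\|u\|_{(K)}=\big\|\min(1,|\zeta|/K)^p\,\widehat u(\zeta)\big\|_{\ell^2}.
\]
Then $(K_-/K)^p=K^{-10}$ and $\sum_KK^{2s}\|u\|_{(K)}^2\lesssim\|u\|_{H^s}^2$.

\begin{lemma}\label{tail}
Let $u=V+g+f$ be a smooth solution of \eqref{zk} on $[t_0,t_1]$, all terms being $2\pi/N$-periodic in $y$. Assume that $V=V(t,x)$ has mean zero and frequencies at most $K_-/10$, and that $\|u\|_\cA+\|V\|_\cA+\|\cL V\|_\cA+\|f\|_{\cH_N}\le A$. If $K\ge K_0(A)$, then, with $C=C(A)$,
\[
\|u(t_1)\|_{(K)}\le C\big(\|u(t_0)\|_{(K)}+K^{-10}\big)\exp\Big(C\int_{t_0}^{t_1}\big(K_-^{-1}+\|\nabla g\|_\cA+[f]_N\big)dt\Big).
\]
\end{lemma}

\begin{proof}
For dyadic $K'\in[K_-,K]$ let $w=P_{>K'/4}u$. The equation gives
\[
\frac d{dt}\langle\m_{K'}(D)u,u\rangle=\Lambda_{K'}(u+P_{\le K'/4}u,\,w),\qquad[w]_*\lesssim_A\|P_{>K'/8}u\| .
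\]
Apply Lemma \ref{energy} (iii), (i), (ii) to the contributions of $V$, $g$, $f$ respectively. Multiply by $(K'/K)^{2p}$ and sum over $K'$. After adding $K^{-20}$, both $\sum(K'/K)^{2p}\langle\m_{K'}u,u\rangle$ and $\sum(K'/K)^{2p}\|P_{>K'/8}u\|^2$ are comparable to $\|u\|_{(K)}^2+K^{-20}$. The corrections $\cC$ are smaller by a factor $O_A(K_-^{-1})$. Gronwall's inequality concludes the proof.
\end{proof}

\section{An excursion of the resonant system}\label{sec3}

In this section we study the resonant part of \eqref{zk}. On a finite set $\cN=-\cN$ of frequencies, with $Z_{-\alpha}=\overline{Z_\alpha}$, it reads
\begin{equation}\label{res}
\dot Z_\gamma=-\frac{ik_\gamma}2\sum_{\alpha+\beta=\gamma,\ \Omega(\alpha,\beta)=0}Z_\alpha Z_\beta .
\end{equation}
Let $|Z|_s^2=\sum|\alpha|^{2s}|Z_\alpha|^2$, and let $\cN_0$ be the set of elements of $\cN$ of the form $(\ell,0)$ with $\ell>0$.

\begin{proposition}\label{model}
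For every $\mathcal K\ge1$ there are a finite set $\cN=-\cN\subset(\Z\setminus\{0\})\times\Z$ and a solution $Z$ of \eqref{res} on $(-\infty,0]$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $\alpha,\beta\in\cN$, $\alpha+\beta\ne0$ and $\Omega(\alpha,\beta)=0$, then $\alpha+\beta\in\cN$.
\item Every real function $\vartheta$ on $\cN_0$ has an odd extension to $\cN$, depending linearly on $\vartheta$, such that $\vartheta_{\alpha+\beta}=\vartheta_\alpha+\vartheta_\beta$ for all the pairs in (a).
\item $|Z(t)-Z^\infty|+|\dot Z(t)|\lesssim e^{\nu t}$ for some $\nu>0$, where the support of $Z^\infty$ is exactly $\pm\cN_0$.
\item $|Z(0)|_s\le1/\mathcal K$, and $|Z(\sigma_0)|_s\ge\mathcal K$ for some $\sigma_0<0$.
\end{enumerate}
\end{proposition}

We first construct the frequencies. For $\alpha=(k,\eta)$ with $k\eta\ne0$ put
\[
\alpha'=(\eta^2/(3k),-\eta),\qquad\alpha^\circ=\alpha+\alpha' .
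\]
Then $\alpha^\circ$ lies on the axis $\eta=0$, and $\Omega(\alpha,\alpha')=0$. By \eqref{om1} this is the only nontrivial resonance of $\alpha$ with the axis. With $q=3k^2+\eta^2$, consider on the open first quadrant the vector field
\[
X(k,\eta)=\frac{12k^2\eta}{q\sqrt{q^2+12k^2\eta^2}}\,(-2k\eta,\,q).
\]
It is tangent to the level curves of $\varphi$, has no zero, and satisfies $|X(\zeta)|\lesssim|\zeta|$. Hence its integral curve $\Gamma$ with $\Gamma(0)=(1,1)$ is defined for all $\sigma\ge0$, and $|\Gamma(\sigma)|\to\infty$. We fix an integer $L\ge5$ and let $n\to\infty$. In this section constants may depend on $L$ unless we say otherwise.

\begin{lemma}\label{chain}
For large $n$ there are $\zeta_0,\dots,\zeta_{2Ln}\in\Q^2$ with the following properties. Let $w_j=\epsilon_j(\zeta_j-\zeta_{j-1})$, where $\epsilon_j=\pm1$ is such that $k_{w_j}>0$.
\begin{enumerate}[label=(\roman*)]
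\item $\zeta_j=\Gamma(\min(j/n,2L-j/n))+O(1/n)$, both coordinates of $w_j$ have size $\sim1/n$, and
\[
\kappa_j:=\big(k_{\zeta_{j-1}}k_{\zeta_j}\big)^{1/2}\big(k_{w_j'}k_{w_j^\circ}\big)^{-1/2}\quad\text{satisfies}\quad|\kappa_j-n/2|\le1/n .
\]
\item The vectors $\pm\alpha,\pm\alpha',\pm\alpha^\circ$, where $\alpha$ runs over the $\zeta_j$ and the $w_j$, are distinct. Two of them with nonzero sum satisfy $\Omega=0$ exactly when, up to a common sign, they are two members of one of the triples $\{\zeta_{j-1},\zeta_j-\zeta_{j-1},-\zeta_j\}$, $\{\alpha,\alpha',-\alpha^\circ\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha=(k,\eta)$ and $\beta\ne0$ be rational, with $k\ne0$. Then $\Omega(\alpha,\beta)$ and $\Omega(\alpha,-\beta)$ cannot both vanish. Otherwise $\nabla\varphi(\alpha)\cdot\beta=0$, so that $\beta=h(-2k\eta,q)$, and
\[
0=\nabla\varphi(\beta)\cdot\alpha=3h^2k(3k^2-\eta^2)(k^2+\eta^2),
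\]
which is impossible. Also $\Omega(\alpha,\alpha)=6\varphi(\alpha)\neq0$. This settles (ii) for two vectors belonging, up to signs, to the same triple.

Take $\zeta_0=(1,1)$, and suppose that $\zeta=\zeta_{j-1}=(k,\eta)$ has been chosen. The conic $\mathcal Q=\{v:\Omega(\zeta,v)=0\}$ is nondegenerate, because $k\ne0$ and $\eta^2\ne3k^2$. It passes through $0$, so its rational points are dense in it, and its tangent at $0$ is $X(\zeta)$.

For small $v\in\mathcal Q$ and $\zeta_j=\zeta+v$, a direct computation gives $\kappa_j=\frac{|X(\zeta)|}{2|v|}(1+O(|v|))$. By continuity, $\kappa_j=n/2$ at a point $v=\pm X(\zeta)/n+O(n^{-2})$ of $\mathcal Q$. We use the sign $+$ for $j\le Ln$ and $-$ afterwards. If at each step we take a rational $v$ close enough to this point, (i) follows from the convergence of Euler's scheme.

It remains to see that (ii) excludes only finitely many $v\in\mathcal Q$. Distinctness is a consequence of the other conditions, since $\Omega(\beta,-\beta)=0$. So we must check that the unwanted values of $\Omega$ are nonzero rational functions on $\mathcal Q$. Put $\alpha_1=v$ and $\alpha_2=-\zeta-v$. These two vectors are exchanged by an involution of $\mathcal Q$, so it suffices to treat $\alpha_1$, $\alpha_1'$ and $\alpha_1^\circ$.

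If $\beta$ is a previously chosen vector and $\Omega(\beta,\alpha_1)$ vanishes on $\mathcal Q$, then $\Omega(\beta,\cdot)=h\,\Omega(\zeta,\cdot)$. The quadratic parts give $\beta=h\zeta$, and the linear parts give $h=1$. This is the intended resonance.

Next let $v$ tend to the point $(0,-2\eta)$ of $\mathcal Q$. Then $\alpha_1'$ and $\alpha_1^\circ$ go to infinity with bounded second coordinate. The previous vectors, and also $\alpha_2,\alpha_2',\alpha_2^\circ$, have limits with nonzero first coordinate. If $\beta$ is any of them, up to sign, then $|\Omega(\alpha_1',\beta)|$ and $|\Omega(\alpha_1^\circ,\beta)|$ tend to infinity. This covers all the remaining pairs.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
Let $\mathcal J=\{n,\dots,2n\}$. Let $\cN$ consist, up to sign, of all the $\zeta_j,w_j,w_j',w_j^\circ$ and of the $\zeta_j',\zeta_j^\circ$ with $j\in\mathcal J$. Lemma \ref{chain} gives (a). For (b), set $\vartheta_{\alpha'}=\vartheta_{\alpha^\circ}$, and $\vartheta=0$ on the $\zeta_j$ and $w_j$.

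System \eqref{res} is invariant under time translations, under $Z\mapsto hZ(h\,\cdot)$, and under dilations of $\cN$ combined with a change of time. So we may work with rational frequencies, and it suffices to find a solution satisfying (c) whose norm $|Z|_s$ drops by an arbitrarily large factor between two times.

\smallskip\emph{The equations.} Put $Z_\alpha=i\sqrt{k_\alpha}\,z_\alpha$ for $k_\alpha>0$, with $z_\alpha$ real. A resonance $\alpha+\beta=\gamma$ with positive first coordinates contributes $\mathsf c z_\alpha z_\beta$ to $\dot z_\gamma$, $-\mathsf cz_\beta z_\gamma$ to $\dot z_\alpha$, and $-\mathsf cz_\alpha z_\gamma$ to $\dot z_\beta$, where $\mathsf c=(k_\alpha k_\beta k_\gamma)^{1/2}$. Denote this coefficient by $\mathsf c_j$ for $(w_j,w_j',w_j^\circ)$, by $\mathsf d_j$ for $(\zeta_{j-1},w_j,\zeta_j)$, and by $\mathsf g_j$ for $(\zeta_j,\zeta_j',\zeta_j^\circ)$. Then
\[
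\mathsf c_j\sim n^{-3/2},\qquad\mathsf d_j\sim n^{-1/2},\qquad\mathsf g_j\sim1,\qquad\mathsf d_j/\mathsf c_j=\kappa_j .
\]
Let $\nu=n^{-(s-1)/2}$, so that $1/n\le\nu^2$. We look for a solution with $z_{\zeta_j}=\xi_j$ and
\[
(z_{w_j},z_{w_j'},z_{w_j^\circ})=\mathsf c_j^{-1}(\epsilon_j\dot\theta_j,\,\epsilon_j\sin\theta_j,\,-\cos\theta_j),\qquad
(z_{\zeta_j'},z_{\zeta_j^\circ})=\nu\mathsf g_j^{-1}(\sin\phi_j,\,-\cos\phi_j).
\]
With $\psi_j=\nu\phi_j/\mathsf g_j$ for $j\in\mathcal J$, system \eqref{res} follows from
\begin{gather}
\ddot\theta_j=\sin\theta_j\cos\theta_j-\epsilon_j\mathsf c_j\mathsf d_j\,\xi_{j-1}\xi_j,\label{pend}\\
\dot\xi=B\xi+\nu G(\psi),\qquad\dot\psi_j=\nu\xi_j\quad(j\in\mathcal J).\label{sig}
\end{gather}
Here $(B\xi)_j=\kappa_j\dot\theta_j\xi_{j-1}-\kappa_{j+1}\dot\theta_{j+1}\xi_{j+1}$, with missing terms omitted, so $B$ is antisymmetric. Also $G_j=\frac\nu{2\mathsf g_j}\sin(2\mathsf g_j\psi_j/\nu)$ for $j\in\mathcal J$, and $G_j=0$ otherwise. In the norm $\|\xi\|_n^2=(n\nu^2)^{-1}\sum\xi_j^2$, the map $G$ is $1$-Lipschitz and $O(1)$.

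\smallskip\emph{The limit problem.} Without the coupling term, \eqref{pend} has the solution $\theta_j^0=2\arctan e^{t-j/n}$. Its velocity is $S(t,j/n)$, where $S(t,\sigma)=\sech(t-\sigma)$. Let $B^0$ be the matrix $B$ formed with $\theta^0$ and with $n/2$ in place of $\kappa_j$.

Fix a nonzero $F\in C_0^\infty((1,2))$, $F\ge0$, independent of $L$ and $n$, and so small that $\mathsf g_jF(j/n)<1$. Let $\Xi$ solve
\[
\p_t\Xi+S\p_\sigma\Xi+\tfrac12(\p_\sigma S)\Xi=0,\qquad\Xi(-\infty,\cdot)=F .
\]
The $L^2$ norm of $\Xi$ is conserved. On the characteristic with $\sigma(-\infty)=\sigma_-$, the quantity $d=\sigma-t$ stays positive and $\sigma=\sigma_-+2/(e^d-1)$. Therefore
\begin{equation}\label{surf}
\operatorname{supp}\Xi(t,\cdot)\subset[t,t+1]\qquad\text{for }t\ge4 .
\end{equation}
Let $T_1=2L-2$. On $(-\infty,T_1]$ the function $\Xi$ is supported in $[1,2L-1]$ and has bounded derivatives. By Taylor's formula, $\xi^*_j=\nu\Xi(t,j/n)$ satisfies $\|\dot\xi^*-B^0\xi^*\|_n\lesssim e^t/n$.

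\smallskip\emph{The fixed point.} Consider the convex set of continuous $\xi$ on $(-\infty,T_1]$ with $\|\xi(t)\|_n\le3\|F\|_{L^2}e^{\nu t}$. For such $\xi$, the last term of \eqref{pend} is $O(\nu^2n^{-1}e^{2\nu t})$.

The linearization of \eqref{pend} at $\theta_j^0$ has solutions $y_1=\dot\theta^0_j=O(e^t)$ and $y_2=O(e^{-t})$ with Wronskian one. The right inverse
\[
f\mapsto -y_2\int_{-\infty}^ty_1f-y_1\int_t^{T_1}y_2f
\]
(with the sign of $y_2$ suitably chosen) and its derivative are bounded for the weight $e^{2\nu t}$, uniformly in $n$. A contraction argument gives $\theta_j$ with $|\theta_j-\theta_j^0|+|\dot\theta_j-\dot\theta_j^0|\lesssim\nu^2n^{-1}e^{2\nu t}$. Consequently
\[
\|B-B^0\|\lesssim\nu^2e^{2\nu t},\qquad\|B^0\|\lesssim ne^t .
\]

With this $B$ we now solve \eqref{sig}, and call the solution $(\tilde\xi,\psi)$. For $B=0$ there is a solution $(\xi^0,\psi^0)$, vanishing at $-\infty$, with $\xi_j^0(0)=\nu F(j/n)$. Indeed, take $\xi^0_j=\nu\mathsf g_j^{-1}\sech(\nu(t-t_j))$ with a suitable $t_j>0$ if $F(j/n)>0$, and $\xi_j^0=0$ otherwise. For $t\le0$ we have $|\xi_j^0|\le2\nu F(j/n)e^{\nu t}$ and $|\dot\xi^0_j|\le\nu|\xi_j^0|$.

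Let $t_0=-2\log n$. Since $B$ is antisymmetric, $Y=(\tilde\xi-\xi^0,\psi-\psi^0)$ obeys
\[
\frac d{dt}\|Y\|_n\le\nu\|Y\|_n+\|B\xi^0\|_n\le\nu\|Y\|_n+C\nu^2e^{3\nu t}\qquad(t\le t_0).
\]
Integrating from $-\infty$, we get a unique solution with $Y=O(e^{3\nu t})$. It satisfies $\|Y\|_n\lesssim\nu e^{3\nu t}$ for $t\le t_0$. In particular $\|\tilde\xi(t_0)-\xi^*(t_0)\|_n\lesssim\nu\log n$.

On $[t_0,T_1]$ we have $\frac d{dt}\tilde\xi=B^0\tilde\xi+O(\nu)$ in the norm $\|\cdot\|_n$, and $B^0$ is antisymmetric. Hence
\begin{equation}\label{close}
\sup_{[t_0,T_1]}\|\tilde\xi-\xi^*\|_n\lesssim\nu\log n\to0 .
\end{equation}
Thus, for large $n$, the map $\xi\mapsto\tilde\xi$ sends our convex set into itself. Its image is locally equicontinuous. By the uniqueness in the two steps above, it is continuous for locally uniform convergence. The Schauder-Tychonoff theorem gives a fixed point, hence a solution of \eqref{res} satisfying (c).

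\smallskip\emph{The norms.} The modes $w_j,w_j',w_j^\circ$ contribute $O(n^{3-2s})=o(n\nu^2)$ to $|Z|_s^2$. The modes $\zeta_j',\zeta_j^\circ$ contribute at most $Cn\nu^2$, with $C$ independent of $L$. The $\zeta_j$ contribute $2\sum\varphi(\zeta_j)|\zeta_j|^{2s-2}\xi_j^2$, and $\varphi(\zeta_j)=2+O(1/n)$. By \eqref{surf} and \eqref{close}, for $n$ large,
\[
|Z(L-1)|_s^2\ge C^{-1}n\nu^2\min_{[L-1,L]}|\Gamma|^{2s-2},\qquad|Z(2L-2)|_s^2\le Cn\nu^2,
\]
with $C$ independent of $L$. The ratio is arbitrarily large when $L$ is large.
\end{proof}

\section{Attaching an excursion to a solution}\label{sec4}

Let $\cT$ be a finite gap torus with set of gaps $\cS$, and let $(\cN,Z)$ be given by Proposition \ref{model}. For large $N$ put
\[
\e=N^{-s},\qquad\mu=N^{1-s},\qquad\text{so that}\quad 1/N=\mu N^{-8c}.
\]
Let $\cT_N$ be the torus obtained from $\cT$ by opening the gaps $|\Psi_{N\ell}|=\e|Z^\infty_{(\ell,0)}|$, for $(\ell,0)\in\cN_0$. In this section, implicit constants are independent of $N$, $T$ and $W$.

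\begin{proposition}\label{step}
Let $a_0\le a<a'<s$ and let $N_*\ge1$ be an integer. There are $\lambda>0$ and arbitrarily large multiples $N$ of $N_*$ for which the following holds with some $\delta=\delta(N)>0$.

Let $T\ge1/\delta$, and let $W$ be a smooth $Y_N$-valued solution on $[-T,0]$ with $\dist_{H^{a'}}(W(t),\cT_N)\le\delta$ for all $t$. Then there are a smooth $Y_N$-valued solution $u$ on $[-T,0]$, a curve $U^\flat(t)\in\cT$ and real phases $\vartheta_\alpha(t)$ such that, setting
\[
E=u-U^\flat-\e\sum_{\alpha\in\cN}Z_\alpha(\mu t)e^{i\vartheta_\alpha}e_{N\alpha},
\]
we have on $[-T,0]$
\begin{gather}
\|u-W\|\lesssim\e e^{\lambda\mu t},\qquad\|E\|\lesssim\e N^{-c}\log N,\label{P1}\\
\|u-U^\flat\|_{H^a}\lesssim N^{a-s},\qquad\|\cL U^\flat+U^\flat\p_xU^\flat\|_{H^2}\lesssim\e,\label{P2}\\
\|E\|_{(K)}\lesssim K^c\Big(\mu K^{-2}+\sup_{[-T,0]}\dist_{L^2}(W,\cT_N)\Big)\qquad\text{for }K\ge N^{1+c/8}.\label{P3}
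\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1: choice of $N$ and $\lambda$.} Let $\cP$ be the finite set of $\alpha\in\Q_{>0}\times\Z_{>0}$ with $\alpha^\circ\in\cN_0$. For $\alpha\in\cP$ put $\lambda_\alpha=(k_\alpha k_{\alpha'})^{1/2}|Z^\infty_{\alpha^\circ}|$, and let $\lambda=\frac12\min(\nu,\min_\cP\lambda_\alpha)$.

Consider the polynomials $3\xi(\ell-\xi)-j^2$ in $\xi$, with $(\ell,0)\in\cN_0$ and $j\in\Z$. Their roots are simple, finitely many are real, and the rational ones lie in $\frac13\Z$. By Weyl's equidistribution theorem there are infinitely many multiples $N$ of $3N_*$ such that $\dist(N\xi,\Z)\gtrsim1$ for every real irrational root $\xi$. We take such an $N$.

Let $(\ell,0)\in\cN_0$ and $\zeta=(k,\eta)\in\Z\times N\Z$, with $k\ne0,N\ell$. Then either $\zeta\in\{N\alpha,N\alpha'\}$ for some $\alpha\in\cP$ with $\alpha^\circ=(\ell,0)$, or
\begin{equation}\label{nonres}
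|3k(N\ell-k)-\eta^2|\gtrsim N+|\zeta| .
\end{equation}
This is clear for $|\zeta|\gg N$. For $|\zeta|\lesssim N$ it holds because $k/N$ is either a root or at distance $\gtrsim1/N$ from the roots.

\smallskip\emph{Step 2: the background.} Define $U(t)\in\cT_N$ and $U^\flat(t)\in\cT$ by requiring that their nonzero Birkhoff coordinates have the same arguments as those of $\Pi W(t)$. Then $\|W-U\|\lesssim\dist_{L^2}(W,\cT_N)$. For any smooth $Y_N$-valued solution $v$, the coordinates $z=\Psi(\Pi v)$ satisfy
\begin{equation}\label{forced}
\dot z_k=i\omega_k(z)z_k+\big(d\Psi(\Pi v)F_v\big)_k,\qquad F_v=-\tfrac12\p_x\Pi\big((v-\Pi v)^2\big).
\end{equation}
Let $\delta\to0$ with $N$ fixed. Then $F_W\to0$ in $L^2$, and the angular velocities of $U$ tend to the frequencies of $\cT_N$. Hence $\cL U+U\p_xU\to0$ in every Sobolev norm. We fix $\delta$ so that $\|F_W\|$, $\|W-U\|_{H^{a'}}$, $[W-U]_N$ and the errors in the angular velocities are at most $N^{-100}$. Then $U^\flat$ and $\p_tU^\flat$ are bounded in every $C^m$, and the second bound in \eqref{P2} holds.

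For $\alpha\in\cN_0$ define $\vartheta_\alpha(t)$ by $\Psi_{Nk_\alpha}(U)=\e Z_\alpha^\infty e^{i\vartheta_\alpha}$. Extend $\vartheta_\alpha-N^3\varphi(\alpha)t$ to $\cN$ by Proposition \ref{model}(b). We obtain phases that are additive on resonances, and by (K3)
\[
\dot\vartheta_\alpha=N^3\varphi(\alpha)+O(1/N),\qquad\alpha\in\cN .
\]
Write $U=U^\flat+U^\sharp+U^r$, where $U^\sharp=\e\sum_{\alpha}Z_\alpha^\infty e^{i\vartheta_\alpha}e_{N\alpha}$. By (K1) and \eqref{dual}, $\|U-U^\flat\|_{H^m}\lesssim\e N^m$ for $m=-2,0,1$. Since $\mathcal FU^r=(\Psi-\mathcal F)(U^\flat)-(\Psi-\mathcal F)(U)$, property (K2) gives $\|U^r\|_{H^{m+1}}\lesssim\e N^m$ for $m=0,1$. Interpolating, also with the $H^{-2}$ bound, we get
\begin{equation}\label{Ur}
\|U^r\|\lesssim\e N^{-2/3},\quad\|U^r\|_{H^1}\lesssim\e,\quad\|U^r\|_{H^2}\lesssim\mu,\quad\|\nabla U^r\|_\cA\lesssim\mu N^{-1/2}.
\end{equation}

\smallskip\emph{Step 3: the approximate solution.} We write $\cO(X)$ for a sum of terms $A(t,x)e_{N\alpha}$, with $\alpha$ in a fixed finite set and $\|A\|_{C^m}\lesssim_mX$ for all $m$. For $\alpha=(k,\eta)$ with $k\ne0$ and $N\alpha\in\Z^2$, and with $q=3k^2+\eta^2$, let
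\[
\chi_\alpha=\Big(1+\frac{ik}{Nq}\p_x^{-1}U^\flat-\frac{k^2}{N^2q^2}\Big(3U^\flat+\frac12(\p_x^{-1}U^\flat)^2\Big)\Big)e_{N\alpha},\qquad\psi_\alpha=\frac{\p_x\chi_\alpha}{iNk}.
\]
For $A=A(t,x)$, the operator $\cL+U^\flat\p_x$ multiplies $e^{iN^3\varphi(\alpha)t}e_{N\alpha}$, when applied to $Ae^{iN^3\varphi(\alpha)t}e_{N\alpha}$, by
\[
A_t-N^2qA_x+3iNkA_{xx}+A_{xxx}+U^\flat(iNkA+A_x).
\]
For the amplitude of $\chi_\alpha$ the terms of order $N$ and $1$ cancel. So, whenever $\dot\vartheta=N^3\varphi(\alpha)+O(1/N)$,
\begin{equation}\label{wkb}
(\cL+U^\flat\p_x)(e^{i\vartheta}\chi_\alpha)=\cO(1/N),\qquad\cL(e^{i\vartheta}\psi_\alpha)+\p_x(U^\flat e^{i\vartheta}\psi_\alpha)=\cO(1/N).
\end{equation}
With $Z=Z(\mu t)$, define the $Y_N$-valued function
\[
\cB=\e\sum_{\alpha}(Z_\alpha-Z_\alpha^\infty)e^{i\vartheta_\alpha}\psi_\alpha+\frac{\e\mu}{2N^3}\sum_{\Omega(\alpha,\beta)\ne0}\frac{k_\alpha+k_\beta}{\Omega(\alpha,\beta)}(Z_\alpha Z_\beta-Z_\alpha^\infty Z_\beta^\infty)e^{i(\vartheta_\alpha+\vartheta_\beta)}e_{N(\alpha+\beta)}.
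\]
Then $\cB=\cO(\e e^{\nu\mu t})$. Let $\cR=\cL\cB+\p_x(W\cB+\frac12\cB^2)$.

Consider the leading terms of $\p_x(U^\sharp\cB+\frac12\cB^2)$. The resonant ones are cancelled by the time derivative of $Z$, thanks to \eqref{res} and Proposition \ref{model}(a),(b). The others are cancelled by $\cL$ applied to the second sum. With \eqref{wkb} this gives
\[
\cR=\cO(\e N^{-1}e^{\nu\mu t})+\p_x\big((U^r+W-U)\cB\big).
\]
Put $\rho(t)=\e N^{-c}e^{\lambda\mu t}$. By \eqref{Ur},
\begin{equation}\label{R}
\|\cR\|\lesssim\e N^{-1}e^{\nu\mu t}\le\mu N^{-7c}\rho,\qquad\|\cR\|_{H^{a-1}}\lesssim\mu/N .
\end{equation}

We look for $u=W+\cB+r$, that is,
\begin{equation}\label{req}
\cL r+\p_x(\Theta r)=-\cR,\qquad\Theta=W+\cB+r/2 .
\end{equation}
The datum $r(-T)$ will be a real combination of the $e_{\pm N\alpha}$ and $e_{\pm N\alpha'}$, $\alpha\in\cP$, with $\|r(-T)\|\lesssim\rho(-T)$. We work on an interval $[-T,t']$ on which
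\begin{equation}\label{boot}
\|r\|\le\rho\log N,\qquad\|r\|_{H^a}\le N^{a-s-c/2}.
\end{equation}
There $u$ is bounded in $H^a$, so it remains smooth. Since $\|r\|_{\cH_N}\lesssim N^{1+\iota}(\|r\|+N^{-a}\|r\|_{H^a})$, it follows from \eqref{R} and \eqref{req} that
\begin{equation}\label{rN}
[r]_N\lesssim\mu N^{-c/3},\qquad[r]_*\lesssim\rho\log N .
\end{equation}

\smallskip\emph{Step 4: high frequencies.} Let $K\ge N^{1+c/8}$, so that $K_-\gg N$, and let $D_K=\mu K^{-2}+\sup_t\|W-U\|_{(K)}$. The terms $U^\flat$, $U^\sharp$, $\cB$ and $r(-T)$ are $O(K^{-10})$ in the norm $\|\cdot\|_{(K)}$. By \eqref{Ur}, $\|W+\cB\|_{(K)}\lesssim D_K$.

For $t\le t_K:=-10\log K/(\lambda\mu)$, \eqref{boot} gives $\|r\|\le K^{-10}$. For later times we apply Lemma \ref{tail}, starting at $\max(t_K,-T)$, with
\[
V=P_{\le K_-/10}U^\flat+U^\sharp,\qquad g=P_{>K_-/10}U^\flat+U^r+\cB,\qquad f=W-U+r .
\]
The integrand in the exponential is $O(\mu e^{\nu\mu t}+\mu N^{-c/3})$, so its integral is $O(1+N^{-c/3}\log K)$. Hence, with $c'=\min(c,\frac{a'-a}2)$ and $N$ large,
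\begin{equation}\label{rK}
\|r\|_{(K)}\lesssim K^{c'}D_K .
\end{equation}
Since $D_K\lesssim\mu K^{-2}+N^{-100}K^{-a'}$, we obtain
\[
\|r\|_{H^a}\lesssim N^{a(1+c/8)}\e N^{-c}\log N+\sum_{K\ge N^{1+c/8}}K^{a+c'}D_K\ll N^{a-s-c/2}.
\]
This improves the second bound in \eqref{boot}.

\smallskip\emph{Step 5: low frequencies.} Let $M=N^{1/2-2c}$. We claim that
\begin{equation}\label{low}
\|P_{\le2M}r\|\lesssim N^{-3c}\rho .
\end{equation}
These frequencies lie on the axis, and $\cB$ contributes $O(N^{-10}e^{\nu\mu t})$ to them. So we compare $z=\Psi(\Pi u)$ with $\tilde z=\Psi(\Pi W)$.

Both sequences are within $O(\mu)$ of $\Psi(U^\flat)$ in $h^1$, and $\|z-\tilde z\|_{h^0}\lesssim\e e^{\lambda\mu t}$. Let $G,\tilde G$ be the forcing terms in \eqref{forced}. Using $L^1(\T)\subset H^{-1}(\T)$ and \eqref{dual}, we find
\[
\|G-\tilde G\|_{h^{-2}}\lesssim\big\|(u-\Pi u)^2-(W-\Pi W)^2\big\|_{L^1}+\|u-W\|\,\|F_W\|\lesssim\e^2e^{\lambda\mu t}.
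\]
At time $-T$ we have $\Pi r=0$, so there $\|z-\tilde z\|_{h^{-2}}\lesssim\e N^{-2}e^{-\lambda\mu T}$.

For $k\le N/2$ with $k\notin\cS$, the coordinate $\tilde z_k$ tends to $0$ with $\delta$. Each $\omega_k$ is Lipschitz in $h^0$ on balls of $h^1$, because these are convex and compact in $h^0$. Decreasing $\delta$, we may assume that $|\omega_k(z)-\omega_k(\tilde z)||\tilde z_k|\le N^{-100}\|z-\tilde z\|_{h^0}$ for all these $k$. We now integrate \eqref{forced}, and the equation for the moduli when $k\in\cS$. Since $\e^2/\mu=\e/N$, this yields
\begin{equation}\label{zz}
\|(z-\tilde z)\mathbf 1_{\cS^c}\|_{h^{-2}}+\sum_{k\in\cS}\big||z_k|-|\tilde z_k|\big|\lesssim\e N^{-1}e^{\lambda\mu t}.
\end{equation}
Here the indices $k>N/2$ are controlled by the bound in $h^0$.

For $k\in\cS$, the function $\omega_k$ is even in $z\mathbf 1_{\cS^c}$, and this sequence is $O(\e)$ in $h^0$. So \eqref{zz} gives $|\omega_k(z)-\omega_k(\tilde z)|\lesssim\e N^{-1}e^{\lambda\mu t}$. A second integration gives $|z_k-\tilde z_k|\lesssim N^{-2}e^{\lambda\mu t}$ for $k\in\cS$.

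Finally, pass from $\tilde z$ to $z$ in two steps. Change first the coordinates in $\cS$, and measure the effect in $L^2$. Then change the others, and measure the effect in $H^{-2}$ by \eqref{dual}. We get
\[
\|P_{\le2M}(u-W)\|\lesssim(N^{-2}+M^2\e N^{-1})e^{\lambda\mu t}\lesssim\e N^{-4c}e^{\lambda\mu t},
\]
which proves \eqref{low}.

\smallskip\emph{Step 6: hyperbolic modes.} Let $\alpha\in\cP$ and $\beta\in\{\alpha,\alpha'\}$, and note that $\alpha''=\alpha$. Put $\theta_\alpha=N^3\varphi(\alpha)t$, and define $\theta_{\alpha'}$ by
\[
-iZ^\infty_{\alpha^\circ}e^{i\vartheta_{\alpha^\circ}}=|Z^\infty_{\alpha^\circ}|\,e^{i(\theta_\alpha+\theta_{\alpha'})}.
\]
By \eqref{om1}, the only resonant term in $U^\sharp\p_x(e^{i\theta_\beta}e_{N\beta})$ is $\mu k_\beta|Z^\infty_{\alpha^\circ}|\,\overline{e^{i\theta_{\beta'}}e_{N\beta'}}$. The other terms have resonance function of size $N^3$, and we remove them as in Step 3. With \eqref{wkb} this gives $\tilde\chi_\beta=e^{i\theta_\beta}\chi_\beta+\cO(\mu N^{-3})$ such that
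\[
\big(\cL+(U^\flat+U^\sharp)\p_x\big)\tilde\chi_\beta=\mu k_\beta|Z^\infty_{\alpha^\circ}|\,\overline{\tilde\chi_{\beta'}}+\cO(1/N).
\]
Let $r_\beta=\int r\,\overline{\tilde\chi_\beta}$, so that $|r_\beta|=|\widehat r(N\beta)|+O(\|r\|/N)$. Define
\[
h^\pm_\alpha=k_\alpha^{-1/2}r_\alpha\pm k_{\alpha'}^{-1/2}\,\overline{r_{\alpha'}} .
\]
Equation \eqref{req} gives $\dot r_\beta=\int r\,\overline{(\cL+\Theta\p_x)\tilde\chi_\beta}-\int\cR\,\overline{\tilde\chi_\beta}$. Moreover $N\|\Theta-U^\flat-U^\sharp\|\lesssim\mu(e^{\nu\mu t}+N^{-c}\log N)$. Writing $o(1)$ for a quantity that tends to $0$ as $N\to\infty$, we conclude that
\begin{equation}\label{hyp}
|\dot h_\alpha^\pm\mp\lambda_\alpha\mu h_\alpha^\pm|\lesssim\mu e^{\nu\mu t}\|r\|+o(1)\mu\rho .
\end{equation}

\smallskip\emph{Step 7: the energy estimate.} By \eqref{req},
\[
\frac d{dt}\langle\m_M(D)r,r\rangle=2\Lambda_M(\Theta,r)-2\langle\cR,\m_M(D)r\rangle .
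\]
We split $\Theta=U^\flat+U^\sharp+(U^r+\cB)+(W-U+r/2)$. The last two groups are handled by Lemma \ref{energy}(i) and (ii), together with \eqref{Ur} and \eqref{rN}. For $U^\flat$ we use Lemma \ref{energy}(iv), noting that $M^{-2}=\mu N^{-4c}$ and $\|\Theta-U^\flat\|_{L^\infty}\lesssim\mu$.

For $U^\sharp$, recall that $\widehat r$ vanishes on $\{k=0\}$. The resonant triples contribute $O(\mu\sum|\widehat r(N\beta)|^2)$, where $\beta$ runs over the frequencies of Step 6. On the other triples, \eqref{om1} and \eqref{nonres} give $|\sfb/\Phi|\lesssim1/R$. By \eqref{nf} they contribute the derivative of a term $O(\e\|r\|^2)$, and an error $O(\e[r]_*^2)$.

Together with \eqref{low}, this produces a function $\mathcal E=\|r\|^2+o(1)\rho^2$ such that
\begin{equation}\label{en}
\dot{\mathcal E}\lesssim\mu\big(|h^+|^2+|h^-|^2+e^{\nu\mu t}\|r\|^2+o(1)\rho^2\big).
\end{equation}

\smallskip\emph{Step 8: shooting.} For each $h\in\mathbb C^\cP$ with $|h|\le\rho(-T)$, there is a unique $r(-T)$ of the form described in Step 3 with $h^+(-T)=h$ and $h^-(-T)=0$. It depends linearly on $h$.

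Define $t_*$ by $e^{\nu\mu t_*}=\omega_*$, where $\omega_*$ is a small constant, and decrease $\delta$ so that $-T<t_*$. Suppose that $t'\le t_*$, and that \eqref{boot} and $|h^+|\le\rho$ hold on $[-T,t']$. Let $\mathcal M=\sup_{[-T,t']}\|r\|/\rho$. By \eqref{hyp}, $|h^-|\lesssim(\omega_*\mathcal M+o(1))\rho$. Integrating \eqref{en}, we get $\mathcal M^2\lesssim1+\omega_*\mathcal M^2$. Hence $\mathcal M\lesssim1$ if $\omega_*$ is small.

With Step 4, this shows that \eqref{boot} persists up to $t_*$ as long as $|h^+|\le\rho$. Moreover, at a time when $|h^+|=\rho$, \eqref{hyp} gives
\[
\frac d{dt}|h^+|\ge(2\lambda-C\omega_*-o(1))\mu\rho>\dot\rho .
\]
Suppose that, for every $h$, the bound $|h^+|\le\rho$ fails before $t_*$. By this transversality, the exit time depends continuously on $h$, and equals $-T$ when $|h|=\rho(-T)$. The value of $\rho(-T)h^+/\rho$ at the exit time is then a retraction of the ball onto its boundary. This contradicts Brouwer's theorem.

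So for some $h$ we have $\|r\|\lesssim\rho$ on $[-T,t_*]$. On $[t_*,0]$, whose length is $O(1/\mu)$, we use $|h^\pm|\lesssim\|r\|$ in \eqref{en}. Gronwall's inequality gives $\|r\|\lesssim\rho$ there too. Thus \eqref{boot} holds on $[-T,0]$.

Finally $E=W-U+U^r+r+\cO(\e/N)$. So \eqref{P1}--\eqref{P3} follow from \eqref{Ur}, \eqref{boot} and \eqref{rK}.
\end{proof}

\section{The unbounded orbit: proof of Theorem \ref{main}}\label{sec5}

\begin{proof}[Proof of Theorem \ref{main}]
The Galilean symmetry $u\mapsto m+u(t,x-mt,y)$ allows us to assume that $U_0$ has mean zero. By (K1), finite gap functions are dense in $H^2_0$. So we may also assume that $U_0$ lies on a finite gap torus $\cT_0$. Fix $a_0<a_1<a_2<\dots<s$, and put $N_0=\delta_0=1$.

\smallskip\emph{The construction.} We choose $Z^j$, $N_j$, $\delta_j$ and $\cT_j$ inductively. A constant $A_j\ge1$, which depends only on the choices of index less than $j$, will appear in \eqref{prop} below. Let $Z^j$ be given by Proposition \ref{model} with $\mathcal K=j+2^jA_j/\tau$. Apply Proposition \ref{step} with $\cT=\cT_{j-1}$, $(a,a')=(a_j,a_{j+1})$ and $N_*=N_{j-1}$. This gives $N_j$, $\delta_j\le2^{-j}$ and $\cT_j=(\cT_{j-1})_{N_j}$.

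We take $N_j$ so large that \eqref{P2} places $u$ within $\delta_{j-1}$ of $\cT_{j-1}$ in $H^{a_j}$. Finitely many further largeness conditions on $N_j$ are imposed below. We write $C_j$ for constants that depend on the previous choices and on $Z^j$, but not on $N_j$. We also write $\mu_j=N_j^{1-s}$.

Given $n$, let $T_n\ge\max(n,1/\delta_1,\dots,1/\delta_n)$. Let $u^{n+1}$ be a KdV solution on $\cT_n$ with $\|u^{n+1}(0)-U_0\|\le\sum_{j\le n}C_jN_j^{-s}$. For $j=n,n-1,\dots,1$, Proposition \ref{step} with $W=u^{j+1}$ produces a solution $u^j$ on $[-T_n,0]$, together with $U^\flat_j$ and $E_j$. All the bounds below are uniform in $n$.

By \eqref{P1}, and interpolation with the bounds in $H^{a_1}$, there is $B_j\ge1$, depending only on the choices of index less than $j$, such that
\begin{equation}\label{conv}
\|u^1(t)-u^j(t)\|_{H^{a_0}}\le B_je^{t/B_j}.
\end{equation}
If the $N_j$ grow fast enough, \eqref{P1} also gives
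\begin{equation}\label{data}
\|u^1(0)-U_0\|\le C_1N_1^{-s}.
\end{equation}

\smallskip\emph{The $H^s$ bound.} Let $I_j$ be the set of dyadic $K\in[N_j^{1/2},N_{j+1}^{1/2})$. For $K\in I_j$ put $t_K=-11B_j\log K$, and let $n>j$ be so large that $t_K\ge-T_n$. We apply Lemma \ref{tail} to $u^1$ on $[t_K,t]$, with $N=1$ and
\[
V=P_{\le K_-/10}U_j^\flat,\qquad g=U_j^\flat-V,\qquad f=u^1-U_j^\flat .
\]
The constant $A$ of that lemma depends only on the choices of index less than $j$. We have
\[
\cL f=-\tfrac12\p_x\big(f(u^1+U_j^\flat)\big)-\big(\cL U_j^\flat+U_j^\flat\p_xU_j^\flat\big).
\]
So, by \eqref{P2} and \eqref{conv}, the integrand in the exponential is a sum of two terms. The integral of the first depends only on the choices of index less than $j$. The second is at most $C_j$ times a negative power of $N_j$. Also $\|u^1(t_K)-u^j(t_K)\|\le K^{-10}$. Therefore, for $N_j$ large,
\begin{equation}\label{prop}
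\sup_{[t_K,0]}\|u^1\|_{(K)}\le A_jK^{1/\log N_j}\big(\|u^j(t_K)\|_{(K)}+K^{-10}\big).
\end{equation}
The factor $K^{1/\log N_j}$ is at most $e^2$ for $K\le N_j^2$, and at most $K^c$ for all $K$.

We multiply \eqref{prop} by $K^s$ and take the $\ell^2$ norm over $I_j$. The function $u^j(t_K)$ has three parts, which we estimate in turn.
\begin{itemize}
\item $\|U_j^\flat\|_{(K)}\le C_jK^{-p}$. This contribution tends to $0$ as $N_j\to\infty$.
\item For $K\le N_j^2$ we have $\mu_jt_K\to0$, so $Z^j(\mu_jt_K)\to Z^j(0)$. The sum over $\cN$ then contributes at most $CA_j|Z^j(0)|_s+o(1)$, with $C=C(s)$. For $K>N_j^2$ its norm $\|\cdot\|_{(K)}$ is at most $C_jK^{-p/2}$.
\item For $K\le N_j^{1+c/8}$, \eqref{P1} gives $K^s\|E_j\|\le C_jN_j^{-c/2}$. For larger $K$ we use \eqref{P3} and $\dist_{L^2}(u^{j+1},\cT_j)\le C_{j+1}N_{j+1}^{-s}$ to get
\[
K^{s+c}\|E_j\|_{(K)}\le C_jK^{s+2c}\big(\mu_jK^{-2}+C_{j+1}N_{j+1}^{-s}\big).
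\]
Here $s+2c<2$, so $K^{s+2c}\le N_{j+1}$ on $I_j$. This contribution is as small as we wish if $N_j$, and then $N_{j+1}$, are large.
\end{itemize}
Since $A_j|Z^j(0)|_s\le2^{-j}\tau$, we can arrange that
\begin{equation}\label{tails}
\Big(\sum_{K\in I_j}K^{2s}\sup_{[t_K,0]}\|u^1\|_{(K)}^2\Big)^{1/2}\le C2^{-j}\tau .
\end{equation}

\smallskip\emph{The limit.} The solutions $u^1$ are bounded in $H^{a_1}$, uniformly in $n$ and $t$. By the equation and the Arzel\`a-Ascoli theorem, a subsequence converges, locally uniformly on $(-\infty,0]$, to some $u$ in $H^{a_0}$. By continuity of the flow, $u$ is the solution of \eqref{zk} with datum $u(0)$.

The bounds \eqref{data} and \eqref{tails} pass to the limit. Since $t_K\to-\infty$, \eqref{tails} shows that $u\in C((-\infty,0];H^s)$. Using \eqref{data} for $|\zeta|\le2N_1^{1/2}$ and \eqref{tails} for the other frequencies, we get $\|u(0)-U_0\|_{H^s}\le C\tau$ if $N_1$ is large.

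Let $\sigma_j<0$ be a time at which $|Z^j(\sigma_j)|_s\ge j$, and let $t_j=\sigma_j/\mu_j=\sigma_jN_j^{s-1}$. By \eqref{conv} and \eqref{P1}, for each frequency $\alpha$ of $Z^j$,
\[
\big|N_j^s|\widehat{u^1}(t_j,N_j\alpha)|-|Z^j_\alpha(\sigma_j)|\big|\le N_j^sB_je^{t_j/B_j}+C_jN_j^{-c}\log N_j+C_jN_j^{-1}.
\]
The last term accounts for the smooth function $U^\flat_j$. The right-hand side tends to $0$ as $N_j\to\infty$. For $N_j$ large we thus have $\|u(t_j)\|_{H^s}\ge j/2$, and $t_j\to-\infty$.

Finally, $u^j$ stays within $\delta_{j-1}$ of functions independent of $y$. So \eqref{conv} gives
\[
\|u(t)-\Pi u(t)\|_{H^{a_0}}\le B_je^{t/B_j}+\delta_{j-1}\qquad\text{for every }j,
\]
and the left-hand side tends to $0$ as $t\to-\infty$. Reversing time and renaming $\tau$ completes the proof.
\end{proof}

\begin{remark}~
\begin{enumerate}[label=(\alph*)]
\item The condition $s<2$ says that the rate $\mu=N^{1-s}$ of an excursion dominates the error $1/N$ in \eqref{wkb}. A formal computation indicates that this error is a true frequency shift, proportional to the mass of the background, which detunes the resonances. We do not know whether unbounded orbits exist for $s\ge2$, or for smooth data.
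\item The condition $s>3/2$ comes from the elementary count \eqref{count}. We expect that the Loomis-Whitney estimates of \cite{KS} would extend the argument to $1<s<2$, but we have not carried this out.
\item The proof gives neither a rate of growth nor a limit in place of the upper limit.
\end{enumerate}
\end{remark}

\begin{thebibliography}{99}
\bibitem{BNZ} A. M. Balk, S. V. Nazarenko, V. E. Zakharov, \emph{On the nonlocal turbulence of drift type waves}, Phys. Lett. A 146 (1990).
\bibitem{B} J. Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume, Part I (2000).
\bibitem{Ch1} X. Chen, \emph{Infinite cascades for the defocusing cubic half-wave equation on the torus}, arXiv:2609.24930.
\bibitem{Ch2} X. Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010).
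\bibitem{CMM} R. C\^ote, Y. Martel, F. Merle, \emph{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. 27 (2011).
\bibitem{CV} R. C\^ote, F. Valet, \emph{Polynomial growth of high Sobolev norms of solutions to the Zakharov-Kuznetsov equation}, arXiv:1912.03148.
\bibitem{GG} P. G\'erard, S. Grellier, \emph{The cubic Szeg\H o equation and Hankel operators}, Ast\'erisque 389 (2017).
\bibitem{GHHMP} M. Guardia, Z. Hani, E. Haus, A. Maspero, M. Procesi, \emph{Strong nonlinear instability and growth of Sobolev norms near quasiperiodic finite-gap tori for the 2D cubic NLS equation}, J. Eur. Math. Soc. 25 (2023).
\bibitem{H} Z. Hani, \emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. 211 (2014).
\bibitem{HPTV} Z. Hani, B. Pausader, N. Tzvetkov, N. Visciglia, \emph{Modified scattering for the cubic Schr\"odinger equation on product spaces and applications}, Forum Math. Pi 3 (2015).
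\bibitem{KM} T. Kappeler, J.-C. Molnar, \emph{On the wellposedness of the KdV/KdV2 equations and their frequency maps}, Ann. Inst. H. Poincar\'e C 35 (2018).
\bibitem{KP} T. Kappeler, J. P\"oschel, \emph{KdV \& KAM}, Springer, 2003.
\bibitem{KST} T. Kappeler, B. Schaad, P. Topalov, \emph{Qualitative features of periodic solutions of KdV}, Comm. Partial Differential Equations 38 (2013); arXiv:1110.0455.
\bibitem{KS} S. Kinoshita, R. Schippa, \emph{Loomis-Whitney-type inequalities and low regularity well-posedness of the periodic Zakharov-Kuznetsov equation}, J. Funct. Anal. 280 (2021).
\bibitem{LLS} D. Lannes, F. Linares, J.-C. Saut, \emph{The Cauchy problem for the Euler-Poisson system and derivation of the Zakharov-Kuznetsov equation}, in Studies in phase space analysis with applications to PDEs, Birkh\"auser, 2013.
\bibitem{LPRT} F. Linares, M. Panthee, T. Robert, N. Tzvetkov, \emph{On the periodic Zakharov-Kuznetsov equation}, Discrete Contin. Dyn. Syst. 39 (2019).
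\bibitem{MM} A. Maspero, F. Murgante, \emph{One dimensional energy cascades in a fractional quasilinear NLS}, arXiv:2408.01097.
\bibitem{NK} J. Nowicki-Koth, \emph{Low-regularity global well-posedness theory for the generalized Zakharov-Kuznetsov equation on $\R\times\T$ and polynomial growth of higher Sobolev norms}, arXiv:2603.24737.
\bibitem{S} R. Schippa, \emph{On the Cauchy problem for higher dimensional Benjamin-Ono and Zakharov-Kuznetsov equations}, Discrete Contin. Dyn. Syst. 40 (2020); arXiv:1903.02027.
\bibitem{ZK} V. E. Zakharov, E. A. Kuznetsov, \emph{Three-dimensional solitons}, Sov. Phys. JETP 39 (1974).
\end{thebibliography}
\end{document}
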